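\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}{Main Result}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
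\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{On admissible groups over function fields of curves in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic zero with residue field $k$ of characteristic $p>0$, and let $F$ be the function field of a curve over $K$. A finite group is admissible over $F$ if it is the Galois group of a maximal subfield of a central division algebra over $F$.

When $k$ is finite, we determine all admissible groups of order prime to $p$. When $k$ is algebraically closed and $F=K(s)$, we determine all admissible groups, of any order. In the second case the Sylow $p$-subgroups must be metacyclic, whereas in equal characteristic they are known to be arbitrary.
\end{abstract}

\section{Introduction}

Let $F$ be a field. Following M. Schacher (\cite{schacher}), a finite group $G$ is called \emph{admissible} over $F$ if some central division algebra over $F$ has a maximal subfield that is Galois over $F$ with group $G$. The problem of finding all admissible groups refines the inverse Galois problem. It is open over $\Q$, and complete answers are known for few fields.

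Let $K$ be a complete discretely valued field with residue field $k$ of characteristic $p>0$, and let $F$ be the function field of a curve over $K$. Suppose first that $k$ is algebraically closed. D. Harbater, J. Hartmann and D. Krashen proved that a group of order prime to $p$ is admissible over $F$ if and only if its Sylow subgroups are abelian of rank at most two (\cite{hhk11}; see \cite{np} for a local analogue). When $K$ has characteristic $p$, Y. Davidov treated groups of all orders and found that the Sylow $p$-subgroups are subject to no condition (\cite{davidov}). These results leave open the groups of order divisible by $p$ when $K$ has characteristic zero.

When $K$ is a $p$-adic field, the problem was open even for groups of order prime to $p$. For such groups, B. S. Reddy and V. Suresh showed that admissibility forces each Sylow subgroup to be cyclic-by-metacyclic-by-cyclic. In the other direction, given enough roots of unity in $K$, they realized over $K(s)$ the groups whose Sylow subgroups are abelian of rank at most four (\cite{rs}).

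In this paper we close the gap between these two conditions, and we settle the case of an algebraically closed residue field for $F=K(s)$. The first answer is expressed by the following notion.

\begin{definition}\label{def:type}
Let $\ell$ be a prime and $q$ an integer prime to $\ell$. A finite $\ell$-group is \emph{of type $q$} if it has generators $a,b,c,d$, possibly trivial, such that the subgroup $\langle a,b,c\rangle$ is normal and, for some $i,j\geq 0$,
\[
ab=ba,\qquad cac^{-1}=a^{q^i},\qquad cbc^{-1}=b^{q^i},\qquad dad^{-1}=a^{q^j}.
\]
\end{definition}

For a curve $C$ over a $p$-adic field $K$, let $Q(C)$ be the set of cardinalities of the residue fields of the finite extensions $K'/K$ with $C(K')\neq\emptyset$.

\begin{result}[Theorem \ref{thm:padic}]\label{res1}
Let $K$ be a finite extension of $\Q_p$ and $F$ the function field of a smooth projective curve $C$ over $K$. Let $G$ be a finite group of order prime to $p$ or, more generally, one whose Sylow $p$-subgroups are abelian of rank at most two. Then $G$ is admissible over $F$ if and only if, for each prime $\ell\neq p$, its Sylow $\ell$-subgroups are of type $q$ for some $q\in Q(C)$.
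\end{result}

A group of type $q^n$ is of type $q$, so one may take $q=|k|$ if $C$ has a rational point. For instance, a group of order prime to $p$ is admissible over $\Q_p(s)$ exactly when all its Sylow subgroups are of type $p$.

\begin{result}[Theorem \ref{thm:closed}]\label{res2}
Let $K$ be a complete discretely valued field of characteristic zero whose residue field is algebraically closed of characteristic $p>0$. A finite group $G$ is admissible over $K(s)$ if and only if each Sylow subgroup $P$ of $G$ has a cyclic normal subgroup $I$ such that $P/I$ is cyclic and the image of $P$ in $\Aut(I)=(\Z/|I|)^\times$ is contained in $\Gal(K(\mu_{|I|})/K)$.
\end{result}

For example, let $K$ be the completion of the maximal unramified extension of $\Q_p$. Then $G$ is admissible over $K(s)$ if and only if its Sylow $p$-subgroups are metacyclic and its other Sylow subgroups are abelian of rank at most two. Thus neither the criterion of \cite{hhk11} nor that of \cite{davidov} extends to all groups in mixed characteristic. The condition in Main Result \ref{res2} is the one that S. Liedahl found for metacyclic groups over number fields (\cite{liedahl}). The restriction to $K(s)$ cannot simply be dropped (Proposition \ref{prop:other}).

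To construct division algebras we follow \cite{hhk11} in gluing one piece for each Sylow subgroup. For Main Result \ref{res1}, the difficulty is that a group of type $q$ can need four generators, so the piece cannot come from a single two-dimensional local field. We obtain it by a second gluing, carried out over the residue field, followed by a lift to characteristic zero. For Main Result \ref{res2}, the difficulty is the necessity of the condition at $p$. There we control wildly ramified Brauer classes by differential forms and deduce that their index equals their period.

Section \ref{sec:nec} proves the necessary conditions at primes other than $p$, and Section \ref{sec:glue} develops the gluing. Main Result \ref{res1} is proved in Section \ref{sec:padic}. Section \ref{sec:wild} treats period and index at $p$, and Main Result \ref{res2} is proved in Section \ref{sec:closed}.

\begin{notation}
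From now on $K$ is a complete discretely valued field of characteristic zero with ring of integers $\OO_K$. Its residue field $k$ has characteristic $p>0$ and is finite or algebraically closed. We let $C$ be a smooth projective connected curve over $K$ and $F=K(C)$. A \emph{model} of $F$ is a regular flat projective $\OO_K$-scheme with function field $F$. For a point $y$ of its closed fibre, $F_y$ is the fraction field of the completed local ring at $y$.

The absolute Galois group of a field $E$ is $G_E$. For a finite group $G$, we identify $H^1(E,G)$ with the set of continuous homomorphisms $G_E\to G$ up to conjugation. For $\chi:G_E\to\Z/n\subset\Q/\Z$ and $u\in E^\times$, we write $(\chi,u)\in\Br(E)$ for the class of the cyclic algebra. Frobenius elements are arithmetic.
\end{notation}

\section{Necessary conditions away from the residue characteristic}\label{sec:nec}

In this section we restrict the Sylow $\ell$-subgroups of an admissible group for $\ell\neq p$. We begin by recalling two known results.

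\begin{theorem}[{\cite[\S 9]{hhk15}}]\label{thm:hhk}
For $\alpha\in\Br(F)$ and any model of $F$, the index of $\alpha$ is the least common multiple of its indices over the fields $F_y$, where $y$ runs through all points, closed or not, of the closed fibre.
\end{theorem}

Next, let $E$ be a complete discretely valued field with residue field $\kappa$ and prime element $\pi$. Consider a class in $\Br(E)$ that is split by an unramified extension; this is automatic if its order is invertible in $\kappa$. It can be written $\alpha_0+(\chi,\pi)$ with $\alpha_0\in\Br(\kappa)$ and $\chi\in H^1(\kappa,\Q/\Z)$. If $Z/\kappa$ is the cyclic extension defined by $\chi$, then (\cite[\S 5]{jw})
\begin{equation}\label{eq:index}
\ind\bigl(\alpha_0+(\chi,\pi)\bigr)=[Z:\kappa]\cdot\ind(\alpha_{0,Z}).
\end{equation}
The following consequence is a form of \cite[Proposition 3.5]{rs}.

\begin{lemma}\label{lem:local}
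Let $L/E$ be a Galois extension, of degree invertible in $\kappa$, which is a maximal subfield of a central division algebra over $E$. Let $\lambda$ be the residue field of $L$. Then there are a cyclic extension $Z/\kappa$ and a class in $\Br(Z)$ which is split by $\lambda Z$ and has index $[\lambda Z:Z]$. In particular, if all finite extensions of $\kappa$ have trivial Brauer group, then $\lambda/\kappa$ is cyclic.
\end{lemma}
\begin{proof}
Write the class of the algebra as $\alpha_0+(\chi,\pi)$, and let $e$ be the ramification index of $L/E$. Since $L$ splits the class, the restriction of $e\chi$ to $\lambda$ vanishes. Hence $[\lambda Z:\kappa]\leq e[\lambda:\kappa]=[L:E]$, and (\ref{eq:index}) gives $[\lambda Z:Z]\leq\ind(\alpha_{0,Z})$. Over the unramified extension of $L$ with residue field $\lambda Z$, the class is both trivial and equal to $\alpha_0$. So $\lambda Z$ splits $\alpha_{0,Z}$, and the inequality is an equality.
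\end{proof}

In the situation of the lemma, the inertia group of $L/E$ is cyclic and $\Gal(L/E)$ acts on it through the cyclotomic character of $\kappa$.

\begin{proposition}\label{prop:nec}
Let $G$ be admissible over $F$, and let $P$ be a Sylow $\ell$-subgroup of $G$ with $\ell\neq p$. If $k$ is algebraically closed, then $P$ is abelian of rank at most two. If $k$ is finite, then $P$ is of type $q$ for some $q\in Q(C)$.
\end{proposition}
\begin{proof}
Let $L$ be a maximal subfield with group $G$ of a central division algebra over $F$, and put $F'=L^P$. The centralizer $D$ of $F'$ is a central division algebra over $F'$ with maximal subfield $L$. Choose a model $\XX$ of $F'$ on which the branch locus of $L/F'$ lies in a divisor with strict normal crossings. The degree of $D$ is a prime power, so by Theorem \ref{thm:hhk} it remains a division algebra over some $E=F'_y$. Then $L\otimes_{F'}E$ is a field with Galois group $P$ over $E$.

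When $k$ is finite, we have $|k(y')|\in Q(C)$ for each closed point $y'$ of $\XX$. Indeed, a regular parameter at $y'$ that does not divide $p$ defines a closed point of the generic fibre, whose field has residue field $k(y')$.

Suppose that $y$ is closed. By Abhyankar's lemma, $P$ is a quotient of $\Z_\ell(1)^2\rtimes G_{k(y)}$. Both assertions follow, the second with $d=1$ and $q=|k(y)|$.

Suppose that $y$ is not closed, and let $I=\langle a\rangle$ be the inertia group at $y$. If $k$ is algebraically closed, then $I$ is central, and $P/I$ is cyclic by Lemma \ref{lem:local} and Tsen's theorem. This proves the first assertion.

If $k$ is finite, then $\kappa=k(y)$ is a global field; let $\F_q$ be its field of constants. Take $Z$ as in Lemma \ref{lem:local}, let $E_Z/E$ be the unramified extension with residue field $Z$, and let $P_1\subset P$ be the image of $G_{E_Z}$. Then $P_1$ is normal, contains $I$, and has cyclic quotient. The Brauer class given by the lemma has prime power index, so it keeps its index over some completion $Z_v$. Hence $\lambda Z\otimes_ZZ_v$ is a field.

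Embed $E_Z$ in a complete discretely valued field $E^*$ with the same prime element and with residue field $Z_v$. Neither the ramification index nor the residue degree of our extension drops, so $G_{E^*}$ maps onto $P_1$. As $E^*$ is a two-dimensional local field, this map factors through $\Z_\ell(1)^2\rtimes G_{k(v)}$, with one factor $\Z_\ell(1)$ mapping onto $I$. This gives $b$ and $c$, with $q^i=|k(v)|$. Let $d$ lift a generator of $P/P_1$. It acts on $I$ through the cyclotomic character of $\kappa$, hence by a power of $q$. So $P$ is of type $q$.

Finally, the closure of $y$ has closed points with residue field $\F_{q^n}$ for all large $n$. Choosing $n$ with $q^n\equiv q\pmod{|P|}$, we see that $P$ is of type $q^n\in Q(C)$.
\end{proof}

\section{Gluing crossed products}\label{sec:glue}

We now reduce the construction of division algebras over $F$ to a problem about one Sylow subgroup and one projective line at a time.

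\begin{definition}
A \emph{$G$-pair} over a field $E$ is an element $(\xi,\alpha)$ of $H^1(E,G)\times\Br(E)$ such that the fixed field of $\ker\xi$ splits $\alpha$.
\end{definition}

A pair for a subgroup of $G$ is also a $G$-pair. If $(\xi,\alpha)$ is a $G$-pair and $|G|$ divides $\ind(\alpha)$, then $\xi$ is surjective and the fixed field of its kernel is a maximal subfield of the division algebra of $\alpha$. So $G$ is then admissible over $E$.

A pair over the function field of a curve is \emph{unramified} at a closed point $x$ if $\xi$ and $\alpha$ both come from the local ring at $x$. It then has a \emph{fibre} at $x$, which is a pair over the residue field. By a \emph{place} of a curve over a complete discretely valued field we mean either a closed point or a discrete valuation of the function field that extends the given one. We view places as points of the analytic curve.

\begin{lemma}\label{lem:glue}
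Let $K_0$ be a complete discretely valued field of any characteristic, $C_0$ a smooth projective connected curve over $K_0$, and $x$ a closed point with separable residue field $K'$. Let $\EE$ be a $G$-pair over $K_0(C_0)$ unramified at $x$. Let $\EE'$ be a $G$-pair over $K'(s)$ which has the same fibre at an unramified rational point $x'$. Let $\Sigma\not\ni x$ and $\Sigma'\not\ni x'$ be finite sets of places of the two curves.

Then there are a closed disc $\Delta\ni x$ in $C_0$ avoiding $\Sigma$, an isomorphism of $\Delta$ with a closed disc in $\PP^1_{K'}\setminus\{x'\}$ containing $\Sigma'$, and a $G$-pair over $K_0(C_0)$ with the following property. It agrees with $\EE$ over the completion at each place outside $\Delta$, and with $\EE'$ over the completion at each place in $\Delta$.
\end{lemma}
\begin{proof}
A $G$-pair over a field $E$ is represented by a $G$-Galois algebra $L$ inside a crossed product $A$ of degree $|G|$. The pair determines $L\subset A$ up to isomorphism, because $H^2(G,L^\times)=\Br(L/E)$. Extend the algebras representing $\EE$ and $\EE'$ to coherent sheaves of algebras on the two curves.

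The analytic local ring at $x$ is the henselian ring of convergent series over $K'$ in a parameter $z$. Over its fraction field, $\EE$ is the base change of its fibre. So its sheaves are constant, with their inclusion and $G$-action, on a punctured disc around $x$. We may assume $x'=\infty$, and the same holds for $\EE'$ there.

Choose $r_1,r_2\in K'^\times$ with $|r_1|$ small and $|r_2|$ large. Identify $\Delta=\{|z|\leq|r_1|\}$ with $\{|s|\leq|r_2|\}$ by $z/r_1=s/r_2$. The sheaves of $\EE$ on the complement of $\{|z|<|r_1|\}$ and those of $\EE'$ on $\Delta$ are isomorphic on the circle $|z|=|r_1|$. We glue them along this circle. By rigid GAGA (\cite{fvdp}) the resulting sheaves and structure maps are algebraic, and their generic fibre is the required pair.
\end{proof}

Let $K'/K$ be finite. Two $G$-pairs over $K'$ are \emph{linked} if they are fibres of one $G$-pair over $K'(s)$ at rational points. A pair is \emph{null} if a chain of links joins it to the trivial pair. This is $R$-equivalence, whose use for Galois covers of the line we take from \cite{ct}.

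\begin{proposition}\label{prop:glue}
Let $G$ be a finite group. Assume that for each prime $\ell$ dividing $|G|$ we are given a Sylow $\ell$-subgroup $P_\ell$, a finite extension $K_\ell/K$ with $C(K_\ell)\neq\emptyset$, and a $P_\ell$-pair $\EE_\ell$ over $K_\ell(s)$ such that
\begin{enumerate}[(i)]
\item $\EE_\ell$ has a null fibre at some rational point;
\item the Brauer class of $\EE_\ell$ has index $|P_\ell|$ over the completion at some place.
\end{enumerate}
Then $G$ is admissible over $F$.
\end{proposition}
\begin{proof}
By the implicit function theorem, $C$ has infinitely many closed points with residue field $K_\ell$. Choose distinct such points $x_\ell$, and start with the trivial $G$-pair over $F$. At $x_\ell$, use Lemma \ref{lem:glue} to insert the first link of the chain in (i). The other end of that link becomes a closed point of $C$ with residue field $K_\ell$, where we insert the second link, and so on. At the end of the chain we insert $\EE_\ell$.

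Do this for every $\ell$, always putting in $\Sigma$ and $\Sigma'$ the points that remain to be used and the places from (ii). The Brauer class of the final pair has index divisible by each $|P_\ell|$, hence by $|G|$.
\end{proof}

The next lemma is our source of null pairs.

\begin{lemma}\label{lem:cyclic}
Let $K'/K$ be finite and let $\phi:G_{K'}\to G$ have cyclic image of order $N$. The pair $(\phi,0)$ is null in each of the following cases:
\begin{enumerate}[(a)]
\item $k$ is algebraically closed;
\item $k$ is finite, $p\nmid N$, and $\phi$ is unramified;
\item $\mu_N\subset K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Proposition 1.3]{cts} there is an exact sequence $1\to\Z/N\to S\to T\to1$, where $S$ and $T$ are tori split by $K'(\mu_N)$ and $T$ is quasi-trivial. The image of $\phi$ in $H^1(K',S)$ is trivial. In case (a) this holds because $K'$ has cohomological dimension one. In case (b) the class comes from $H^1(\OO_{K'},S)$, which vanishes by Lang's theorem. In case (c) the torus $S$ is split.

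Thus $\phi$ is the fibre of $S\to T$ at a point of $T(K')$. Since $T$ is open in an affine space, we can pull back $S\to T$ to a line through this point and the identity.
\end{proof}

All our pieces come from one construction. Let $P$ be a finite group with normal subgroups $I\subset P_1$, where $I$ is cyclic of order $e$ and $P/P_1\simeq\Z/f$. Put
\[
\tilde P=P\times_{\Z/f}\Z/ef,
\]
and let $\theta:\tilde P\to\Aut(I)=(\Z/e)^\times$ be given by conjugation. For a field $E$ in which $e$ is invertible, call a homomorphism $\psi=(\phi,\chi):G_E\to\tilde P$ \emph{cyclotomic} if $\theta\psi$ is the cyclotomic character modulo $e$.

Let $\psi$ be cyclotomic, and fix an isomorphism $\iota:\mu_e(\bar E)\to I$. For $y\in E^\times$, the formula
\[
\phi_y(g)=\iota\bigl(g(y^{1/e})/y^{1/e}\bigr)\,\phi(g)
\]
defines a homomorphism $G_E\to P$. Let $E_\psi$ be the fixed field of $\phi^{-1}(I)$. It contains $\mu_e$, and the restriction of $\phi$ to $G_{E_\psi}$ is the Kummer character of some $u\in E_\psi^\times$. We put
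\[
o(\psi)=(\chi,u)\in\Br(E_\psi).
\]

\begin{lemma}\label{lem:twist}
Let $\psi=(\phi,\chi):G_E\to\tilde P$ be cyclotomic, with $o(\psi)=0$.
\begin{enumerate}[(i)]
\item For $y\in E^\times$ and $\alpha_0\in\Br(E_\psi/E)$, the element $(\phi_y,\alpha_0+(\chi,y))$ is a $P$-pair.
\item If $E$ is finite over $K$ and $(\phi,0)$ is null, then $(\phi_y,(\chi,y))$ is null for every $y\in E^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fixed field of $\ker\phi_y$ is $L=E_\psi((uy)^{1/e})$. The restriction of $\chi$ to $G_{E_\psi}$ takes values in $f\Z/ef\Z$, so it is killed by $e$. Hence $(\chi,y)_L=-(\chi,u)_L=0$, which proves (i). For (ii), apply (i) over $E(s)$. The pair $(\phi_s,(\chi,s))$ has fibre $(\phi,0)$ at $s=1$ and the given pair at $s=y$.
\end{proof}

\section{Admissibility over function fields of $p$-adic curves}\label{sec:padic}

In this section $k$ is finite. We construct the pieces required by Proposition \ref{prop:glue}, first over a finite field and then in characteristic zero.

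Let $P$ be an $\ell$-group of type $q$, where $q$ is a power of $p$, with generators as in Definition \ref{def:type}. Put $I=\langle a\rangle$ and $P_1=\langle a,b,c\rangle$, and define $e,f,\tilde P,\theta$ as above. Let $N=|\tilde P|$. We regard $b$ and $c$ as the elements $(b,0)$ and $(c,0)$ of $\tilde P$.

Inside the cyclic group $\langle q\rangle\subset(\Z/N)^\times$, the preimage of $\theta(\tilde P)$ is generated by a power of $q$ and contains $q^i$. After replacing $q$ by this power and changing $i$, we may assume that
\begin{equation}\label{eq:q}
\theta(\tilde P)=\langle q\rangle\subset(\Z/e)^\times,\qquad\theta(c)=q^i,\qquad cbc^{-1}=b^{q^i},\qquad i\geq1.
\end{equation}
To \emph{enlarge} $q$ will mean to replace it by $q^n$, where $n$ is large and congruent to $1$ modulo a sufficiently divisible integer. This preserves (\ref{eq:q}). For a given cover of $\PP^1_{\F_q}$, it also preserves the degrees, decomposition groups and inertia groups of finitely many given closed points.

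Gluing is not available over a finite field, but it becomes so after enlarging $q$. The method, which is to glue over a Laurent series field and then specialize, is the one used for large fields in \cite{pop}.

\begin{lemma}\label{lem:ffglue}
Let $\psi:G_{\F_q(s)}\to\tilde P$ be cyclotomic and unramified at distinct closed points $x_1,\dots,x_r$. For each $\nu$, let $\psi_\nu$ be a cyclotomic homomorphism over $\F_q(x_\nu)(s)$, unramified outside $\{0,\infty\}$, whose fibre at $s=1$ is the fibre of $\psi$ at $x_\nu$. Let $\Sigma$ be the disjoint union of the set of ramified points of $\psi$ and the sets $\{0,\infty\}$ on the $r$ lines.

Then, after enlarging $q$, there is a cyclotomic $\psi':G_{\F_q(s)}\to\tilde P$ and an injection of $\Sigma$ into the closed points of $\PP^1_{\F_q}$, outside whose image $\psi'$ is unramified. The injection preserves degrees over $\F_q$ and, up to conjugacy, decomposition and inertia groups.
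\end{lemma}
\begin{proof}
Extend scalars to $K_0=\F_q((u))$ and apply Lemma \ref{lem:glue} at $x_1,\dots,x_r$, with trivial Brauer classes. We obtain a smooth $\tilde P$-cover $Y\to\PP^1_{K_0}$, unramified outside closed points $y\otimes K_0$ indexed by $y\in\Sigma$. The reduced fibre over such a point is $Y_y\otimes K_0$, where $Y_y$ is the reduced fibre over $y$ of the original cover. The quotient $Y/\ker\theta$ is unramified over $\PP^1_{K_0}$, hence constant. Its fibre at a rational point outside the discs shows that it is the cyclotomic cover.

The smooth cover, the disjoint marked points, their reduced fibres and the description of the quotient all spread out over a finitely generated $\F_q$-subalgebra $B\subset K_0$. Since $\F_q$ is algebraically closed in $K_0$, the algebra $B$ is geometrically integral. By the Lang--Weil estimates it has an $\F_{q^n}$-point for every large $n$. Specialize at such a point, with $n$ prime to the degrees of all points of the $Y_y$. The reduced fibres become $Y_y\otimes\F_{q^n}$, and they determine the decomposition and inertia groups.
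\end{proof}

\begin{lemma}\label{lem:residual}
After enlarging $q$, there is a surjective cyclotomic homomorphism $\psi:G_{\F_q(s)}\to\tilde P$ with $o(\psi)=0$ which has decomposition groups conjugate to $\langle b,c\rangle$ at two closed points $y_1,y_2$.
\end{lemma}
\begin{proof}
Choose $g\in\tilde P$ with $\theta(g)=q$, and start from the constant homomorphism that sends Frobenius to $g$. Take $M$ large with $g^M=1$ and $q^M\equiv1\pmod{\ell N}$. For each $h\in\ker\theta$, consider over $\F_{q^M}(s)$ the Kummer character of $s$ followed by a surjection $\mu_N\to\langle h\rangle$. Using Lemma \ref{lem:ffglue}, insert these homomorphisms at distinct points of degree $M$.

The image of the resulting homomorphism contains a conjugate of each $h\in\ker\theta$ and maps onto $\theta(\tilde P)$. So it maps onto the abelianization of the $\ell$-group $\tilde P$, and it equals $\tilde P$. The geometric monodromy group is normal and contains the inertia groups, so it equals $\ker\theta$.

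Since $\theta(c)=q^i$, the Chebotarev theorem gives, after enlarging $q$, an unramified point of degree $i$ with Frobenius conjugate to $c$. The Galois group of $\bar\F_q(s^{1/N})$ over $\F_{q^i}(s)$ is $\mu_N\rtimes\hat\Z$, where $\hat\Z$ fixes $s^{1/N}$. By (\ref{eq:q}), sending a generator of $\mu_N$ to $b$ and Frobenius to $c$ defines a cyclotomic homomorphism. Its Frobenius at $s=1$ is $c$, and its decomposition groups at $0$ and $\infty$ are $\langle b,c\rangle$. Insert it by Lemma \ref{lem:ffglue}.

We obtain $\psi=(\phi,\chi)$ and the points $y_1,y_2$, and $\psi$ is surjective for the same reason as before. At every other ramified point, the decomposition group is cyclic and the residue field contains $\mu_{\ell N}$.

It remains to check that $o(\psi)$ vanishes at each place of the global field $E_\psi$. This class is the cup product of the restrictions of $\chi$ and $\phi$, two characters killed by $e$. Above an unramified point both are unramified, so their product vanishes. Above $y_1$ and $y_2$ the character $\chi$ is trivial. At the remaining places both characters factor through one cyclic group, so they are multiples of the Kummer character of a single element $v$. Their product is then a multiple of the degree $e$ symbol $(v,v)=(v,-1)$. This is zero because $-1$ is an $e$-th power there.
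\end{proof}

To pass to characteristic zero we use two standard facts. Let $\mathcal V$ be the complement of a finite \'etale divisor in a smooth proper curve over a complete discrete valuation ring of residue characteristic $p$, and let $V$ be its closed fibre. First, Galois covers of $V$ of order prime to $p$ lift uniquely to $\mathcal V$, and the lifts are schemes of the same kind (\cite[Expos\'e XIII]{sga1}). Second, for $N$ prime to $p$, restriction gives an isomorphism
\begin{equation}\label{eq:br}
\Br(\mathcal V)[N]\simeq\Br(V)[N].
\end{equation}
Indeed, $H^2(\mathcal V,\mu_N)\simeq H^2(V,\mu_N)$ by purity and proper base change, and line bundles lift.

\begin{theorem}\label{thm:padic}
Let $K$ be a finite extension of $\Q_p$, and let $G$ be a finite group whose Sylow $p$-subgroups are abelian of rank at most two. Then $G$ is admissible over $F$ if and only if, for each prime $\ell\neq p$, its Sylow $\ell$-subgroups are of type $q$ for some $q\in Q(C)$.
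\end{theorem}
\begin{proof}
The condition is necessary by Proposition \ref{prop:nec}. For the converse we verify the hypotheses of Proposition \ref{prop:glue}.

Let $P$ be a Sylow $\ell$-subgroup with $\ell\neq p$. The set $Q(C)$ is closed under taking powers. So there is a finite extension $K'/K$ with $C(K')\neq\emptyset$ over whose residue field $\F_q$ Lemma \ref{lem:residual} provides $\psi,y_1,y_2$. Let $U\subset\PP^1_{\F_q}$ be the complement of $y_1$, $y_2$ and the ramified points. Enlarging $q$, we may assume that $U(\F_q)\neq\emptyset$. Lift $U$ to the complement $\mathcal U$ of a finite \'etale divisor in $\PP^1_{\OO_{K'}}$, and lift $\psi=(\phi,\chi)$ to $\pi_1(\mathcal U)$. By uniqueness, the lift is cyclotomic.

Let $\mathcal V\to\mathcal U$ be the resulting cover with group $P/I$. Its function field is $E_\psi$, where $E=K'(s)$. The class $o(\psi)$ is a cup product of two \'etale classes on $\mathcal V$, and it vanishes on the closed fibre. So it is zero by (\ref{eq:br}).

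Put $m=|P_1/I|$. Let $\alpha_0\in\Br(\mathcal U)$ be the lift of the class in $\Br(\F_q(s))$ that has invariant $1/m$ at $y_1$, invariant $-1/m$ at $y_2$, and no other nonzero invariant. The $P/I$-cover has local degree $m$ at $y_1$ and $y_2$. So it splits $\alpha_0$, first on the closed fibre and then on $\mathcal V$ by (\ref{eq:br}). For a prime element $\pi$ of $K'$, Lemma \ref{lem:twist} (i) shows that
\[
\EE_\ell=\bigl(\phi_\pi,\ \alpha_0+(\chi,\pi)\bigr)
\]
is a $P$-pair over $K'(s)$.

The reduction of $\chi$ has order $ef$ and is split at $y_1$. By (\ref{eq:index}), the Brauer class of $\EE_\ell$ therefore has index $efm=|P|$ over the completion at the Gauss valuation.

Now take a point of $\mathcal U(\OO_{K'})$. The fibre of $\alpha_0$ lies in $\Br(\OO_{K'})=0$. The fibre $\psi_0$ of $\psi$ is unramified, so it has cyclic image and $o(\psi_0)=0$. Hence the fibre of $\EE_\ell$ is null, by Lemmas \ref{lem:cyclic} (b) and \ref{lem:twist} (ii).

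Finally, let $P=\langle a\rangle\times\langle d\rangle$ be a Sylow $p$-subgroup, and take $I=P_1=\langle a\rangle$. Choose $K'\supset\mu_{|P|}$ with $C(K')\neq\emptyset$. Let $\psi=(\phi,\chi):G_{K'}\to\tilde P$ be unramified and send Frobenius to $(d,1)$. It is cyclotomic, and $o(\psi)=0$ because $\phi$ is trivial on $\phi^{-1}(I)$. The pair $\EE_p=(\phi_s,(\chi,s))$ has index $|P|$ at the place $s=0$. Its fibre at $s=1$ is null by Lemma \ref{lem:cyclic} (c).
\end{proof}

\begin{corollary}
Let $G$ have order prime to $p$. Assume that each Sylow $\ell$-subgroup of $G$ is metacyclic, or abelian of rank at most four, or of order at most $\ell^4$. Then $G$ is admissible over the function field of every curve over every finite extension of $\Q_p$.
\end{corollary}
\begin{proof}
We check Definition \ref{def:type} with $i=j=0$. The abelian case is clear, and in the metacyclic case we take $a=c=1$. A nonabelian group of order at most $\ell^4$ has an abelian subgroup of index $\ell$, which we use as $\langle a,b,c\rangle$. If it has rank at most two, take $a=1$. Otherwise it is elementary abelian of rank three, and has a basis whose first element is central.
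\end{proof}

\begin{ex}
The necessary condition of \cite{rs} is not sufficient, and the answer depends on $q$. Let $p\neq3$ and $P=(\Z/3\wr\Z/3)\times\Z/3$. We claim that $P$ is admissible over $\Q_p(s)$ if and only if $p\not\equiv\pm1\pmod9$.

The wreath product is a Sylow subgroup of $S_9$, so it contains with index three the group $\langle b,c\mid b^9=c^3=1,\ cbc^{-1}=b^4\rangle$. Taking for $a$ a generator of the second factor, we see that $P$ is of type $p$ when $4$ is a power of $p$ modulo $9$. If instead $p\equiv\pm1\pmod 9$, the subgroup $\langle a,b,c\rangle$ of Definition \ref{def:type} would be abelian, because $P$ has exponent nine. It would have index three, because the abelianization of $P$ has exponent three. But the only abelian subgroup of index three has rank four.
\end{ex}

\section{Period and index at the residue characteristic}\label{sec:wild}

In this section $k$ is algebraically closed. We show that Brauer classes of $p$-power order over $F$ have index equal to their order. R. Parimala and V. Suresh proved, for perfect $k$, that the index divides the square of the order (\cite{ps}), but that bound is not enough for us. We use the filtration of Bloch and Kato (\cite{bk}) and a blow-up argument modelled on Kato's treatment of characters (\cite{kato94}).

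We may assume that $\mu_p\subset K$. By the Merkurjev--Suslin theorem, $\Br(E)[p]=K_2(E)/p$ for every field $E\supset K$. A single symbol has index at most $p$.

\begin{lemma}\label{lem:val}
Suppose that $\alpha\in\Br(F)[p]$ has index greater than $p$. Then there is a valuation $w$ of $F$ of rank one, with residue field $k$, such that $\alpha$ has index greater than $p$ over the henselization of $F$ at $w$. Moreover, the valuation ring of $w$ is the union of a sequence of quadratic transforms of the local ring of a model at a closed point.
\end{lemma}
\begin{proof}
First consider the valuation attached to a prime divisor on a model. Its residue field $\kappa$ has trivial Brauer group. If $\alpha$ is split by an unramified extension of the completion, its index there is at most $p$ by (\ref{eq:index}). If not, then $\kappa$ has characteristic $p$ and $[\kappa:\kappa^p]=p$. Over a complete discretely valued field with such a residue field, a class of order $p$ that is split by no unramified extension has index $p$ (\cite[\S4, Lemma 5]{kato79}). So in all cases $\alpha$ has index at most $p$ over the completion, and hence over the henselization.

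Call a point $y$ of the closed fibre of a model \emph{bad} if $\alpha$ has index greater than $p$ over $F_y$. Bad points exist by Theorem \ref{thm:hhk}. By the above, each generic point of the closed fibre has an \'etale neighbourhood over whose function field the index is at most $p$. As $k$ is algebraically closed, no closed point in the image of this neighbourhood is bad. So the bad points are closed and finite in number.

Blow them all up and repeat. Bad points lie over bad points, so there is an infinite sequence of infinitely near bad points. The union of their local rings is the ring of a valuation $w$ of rank at most two (\cite{abhyankar}). Henselization commutes with this union, so $\alpha$ has index greater than $p$ over the henselization of $F$ at $w$.

Suppose that $w$ has rank two. The centre of its rank one coarsening is then a prime divisor on one of our models. The henselization at $w$ contains the henselization at this divisor, which contradicts the first paragraph.
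\end{proof}

Fix such a valuation $w$, and let $L$ be the henselization. All symbols below are taken in $K_2(L)/p$, written additively. We identify elements of $k$ with their Teichm\"uller lifts, which are $p$-th powers. Put $\gamma=p\,w(p)/(p-1)$. Since $k$ is algebraically closed, Hensel's lemma shows that $1+y$ is a $p$-th power in $L$ when $w(y)\geq\gamma$.

A \emph{chart} $(R,t,x)$ consists of one of the local rings $R$ in the sequence of Lemma \ref{lem:val} and generators $t,x$ of its maximal ideal $\m$, such that $p$ lies in $R^\sharp=R[1/tx]^\times$. Every unit of $R$ is the product of a $p$-th power and an element of $1+\m$. For nonzero $y,y'\in\m$ we have
\begin{gather}
\{1-y,1-y'\}=\Bigl\{1-yy',\,-y\,\frac{1-y'}{1-y}\Bigr\},\label{eq:st}\\
1-y^p\in(1-y)^p(1+pyR).\label{eq:frob}
\end{gather}
The first is the Steinberg relation for $(1-y)/(1-yy')$, and the second follows from the binomial formula.

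For an ideal $\fa\subset\m$ generated by monomials in $t$ and $x$, let $U(\fa)$ be the subgroup generated by $\{1+\fa,R^\sharp\}$. As $w$ has rank one, $U(\m^n)=0$ for large $n$. The group $1+\fa$ is generated by the elements $1-y$ with $y\in\fa\cap R^\sharp$. So for such $y$, and for $y'$ in another monomial ideal $\fb\subset\m$, (\ref{eq:st}) gives
\begin{equation}\label{eq:prod}
\begin{gathered}
\{1+\fa,1+\fb\}\subset U(\fa\fb),\\
\{1-y,1-y'\}\equiv\{1-yy',y\}\pmod{U(\fa\fb\m)}.
\end{gathered}
\end{equation}
Call two Laurent monomials in $t,x$ \emph{independent} if their exponent vectors form a basis of $\F_p^2$.

\begin{lemma}\label{lem:absorb}
An element $\alpha\in K_2(L)/p$ is a single symbol in each of the following cases:
\begin{enumerate}[(i)]
\item $\alpha\equiv\{1-cz,z'\}$ modulo $U(z\m)$, where $c\in k^\times$ and the monomials $z\in\m$ and $z'$ are independent;
\item $\alpha\equiv\{t^r,x\}$ modulo $U(\m)$, where $p\nmid r$.
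\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), suppose that $\alpha\equiv\{1-y,B\}$ modulo $U(z\m^n)$, with $n\geq1$, $y\in zR^\times$ and $B\in z'R^\times$. The group $R^\sharp$ is generated by $y$, $B$, $1+\m$ and $p$-th powers. Hence, by (\ref{eq:prod}), there are $u\in z\m^n$ and $y'\in\m^n$ such that, modulo $U(z\m^{n+1})$,
\begin{align*}
\alpha&\equiv\{1-y,B\}+\{1+u,B\}+\{1-yy',y\}\\
&\equiv\{(1-y)(1+u),\,B(1-y')\}.
\end{align*}
The last symbol has the same form as $\{1-y,B\}$. We can therefore increase $n$ until $U(z\m^n)=0$.

In case (ii), suppose that $\alpha\equiv\{A,B\}$ modulo $U(\m^n)$, with $A\in t^rR^\times$ and $B\in xR^\times$. Modulo $U(\m^{n+1})$, the difference is $\{1+u,B\}+\{A,1+u'\}$ for some $u,u'\in\m^n$. So $\alpha\equiv\{A(1+u),B(1+u')\}$, and we conclude in the same way.
\end{proof}

\begin{lemma}\label{lem:rr2}
If $w$ has rational rank two, then every $\alpha\in K_2(F)/p$ becomes a single symbol over $L$.
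\end{lemma}
\begin{proof}
By embedded resolution of curves, there is a chart such that $w(t)$ and $w(x)$ are linearly independent over $\Q$ and $\alpha$ is a sum of symbols with entries in $R^\sharp$. Then $\alpha\equiv\{t^r,x\}$ modulo $U(\m)$ for some $r$. By Lemma \ref{lem:absorb} (ii), we may assume that $0\neq\alpha\in U(\m)$.

For a monomial $z\in\m$, let $\fa_z$ and $\fa_z^+$ be the ideals generated by the monomials of value $\geq w(z)$ and $>w(z)$, respectively. Only finitely many monomials have value less than $\gamma$. So we can choose $z$ of largest value with $\alpha\in U(\fa_z)$, and then $w(z)<\gamma$. Modulo $U(\fa_z^+)$, we can write $\alpha\equiv\{1-c_1z,z_1\}+\{1-c_2z,z_2\}$ with $c_1,c_2\in k$, for any independent $z_1,z_2$.

If $z$ were the $p$-th power of a monomial, then (\ref{eq:frob}) and the inequality $w(z)<\gamma$ would put both terms in $U(\fa_z^+)$, against the choice of $z$. So we may take $z_2=z$. The second term then vanishes by the Steinberg relation, and $c_1\neq0$. Further quadratic transforms change $t,x$ by invertible monomial substitutions. After finitely many of them we have $\fa_z^+\subset z\m$, and Lemma \ref{lem:absorb} (i) applies.
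\end{proof}

Assume now that $w$ has rational rank one. Given a chart, write $w(x)/w(t)=a/b$ in lowest terms and put $\eta=x^b/t^a$. Choose a Laurent monomial $t'$ with $w(t')=w(t)/b$, taking $t'=t$ if $b=1$. Then $t'$ and $\eta$ generate the group of Laurent monomials. Let $\eta_0\in k^\times$ be the residue of $\eta$, and put $x'=\eta-\eta_0$.

By the Euclidean algorithm, the localization $R'$ of $R[t',\eta^{\pm1}]$ at the centre of $w$ is an iterated quadratic transform of $R$, and $(R',t',x')$ is a chart. We call it the \emph{successor} of $(R,t,x)$. It satisfies
\begin{equation}\label{eq:succ}
\m\subset t'R',\qquad R^\sharp\subset R'[1/t']^\times,\qquad R'/t'R'=k[x']_{(x')}.
\end{equation}

Let $(R,t,x)$ be a chart that is itself a successor. Then $p$ is a unit times a power of $t$, and we define $\epsilon$ by $\gamma=\epsilon\,w(t)$. For $i\geq1$, let $U_i$ be the subgroup generated by $\{1+t^iR,R[1/t]^\times\}$. It is zero for $i\geq\epsilon$. Put $\bar R=R/tR$ and $\Omega=\bar R\dlog t\oplus\bar R\,dx$. As in \cite[\S4]{bk}, there is a surjective homomorphism
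\[
\rho_i:\Omega\to U_i/U_{i+1},\qquad u\dlog v\mapsto\{1+ut^i,v\}\quad(u\in R,\ v\in R[1/t]^\times).
\]

Let us recall why it is well defined. Modulo $U_{i+1}$, the symbol is additive in $u$ and vanishes for $u\in tR$. By (\ref{eq:st}) it also vanishes for $v\in1+tR$. By \cite[Lemma 4.2]{bk}, $\Omega^1_{\bar R}$ is the quotient of $\bar R\otimes\bar R^\times$ by the relations $\sum u_\nu\otimes u_\nu=\sum u'_\nu\otimes u'_\nu$, for units with $\sum u_\nu=\sum u'_\nu$. These relations are respected because $\{1+ut^i,u\}=-\{1+ut^i,-t^i\}$.

Applying (\ref{eq:st}) with $y=x$ and $y'=-ut^i$, we also find that $\{1+ut^ix,x\}$ lies in $U_i$ and represents $\rho_i(u\,dx)$. Finally, define
\[
d_i:\Omega\to\bar R\,dx,\qquad d_i(u\dlog t+\omega)=i\omega-du\quad(\omega\in\bar R\,dx).
\]
This is the coefficient of $t^i\dlog t$ in the differential of $t^i(u\dlog t+\omega)$.

A \emph{reduced expression} for an element of $K_2(L)/p$ is a finite sum
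\[
\sum_{(i,j)\in S}\{1-c_{ij}t^ix^j,\,z_{ij}\},
\]
where $i,j\geq1$, $c_{ij}\in k^\times$, and the monomials $t^ix^j$ and $z_{ij}\in\{t,x\}$ are independent. If $S\neq\emptyset$, its \emph{height} is the second coordinate of the lexicographically least element of $S$. The next lemma reads off the height from a differential.

\begin{lemma}\label{lem:reduced}
Every $\alpha\in U_i$ has a reduced expression in which all exponents of $t$ are at least $i$. Suppose that $i<\epsilon$, that $\alpha$ represents $\rho_i(\omega)$, and that $d_i\omega$ is nonzero and vanishes to order $\mu$ at $x=0$. Then the expression can be chosen of height $\mu+1$.
\end{lemma}
\begin{proof}
We use descending induction on $i$, and may assume $i<\epsilon$. For large $n$ we have $\rho_i(x^n\Omega)=0$. So we can replace $\omega$ by a long initial part of its expansion, which is a finite sum of terms
\[
\omega_j=x^j(c_j\dlog t+c_j'\dlog x),\qquad j\geq0,\quad c_j,c_j'\in k,\quad c'_0=0.
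\]
We have $d_i\omega_j=(ic_j'-jc_j)\,x^j\dlog x$.

If $p$ divides both $i$ and $j$, then $d_i\omega_j=0$. In this case $\rho_i(\omega_j)=0$ as well, by (\ref{eq:frob}) and the inequality $i<\epsilon$.

Otherwise, choose $z_{ij}\in\{t,x\}$ independent of $t^ix^j$. By the Steinberg relation, $\rho_i$ kills $k\cdot x^j\dlog(t^ix^j)$, and so does $d_i$. Modulo this line, $\omega_j=-c_{ij}x^j\dlog z_{ij}$ for some $c_{ij}\in k$. Here $c_{ij}\neq0$ exactly when $d_i\omega_j\neq0$, which forces $j\geq1$.

Thus $\alpha$ is congruent modulo $U_{i+1}$ to a reduced expression whose indices are the $(i,j)$ with $d_i\omega_j\neq0$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:rr1}
If $w$ has rational rank one, then every $\alpha\in K_2(F)/p$ becomes a single symbol over $L$.
\end{lemma}
\begin{proof}
We may assume that $\alpha\neq0$ over $L$. Choose a chart in which $\alpha$ is a sum of symbols with entries in $R^\sharp$. By (\ref{eq:succ}), in its successor $\alpha$ is a sum of symbols in $\{1+\m,R[1/t]^\times\}$, and in the next successor $\alpha\in U_1$. So there $\alpha$ has a reduced expression, of some height $h\geq1$.

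We claim that in the successor $(R',t',x')$ it has a reduced expression of height $h'$, where
\begin{equation}\label{eq:height}
h'-1\leq(h-1)/b.
\end{equation}
Let $i'$ be the minimum of $bi+aj$ on $S$, and let $S_0\subset S$ be the set where it is attained. Then $\alpha$ lies in the group $U_{i'}$ of the new chart. As $\alpha\neq0$, the integer $i'$ is smaller than the new value of $\epsilon$.

For $(i,j)\in S_0$, write $t^ix^j=t'^{\,i'}\eta^{r_{ij}}$. All these indices satisfy $1\leq j\leq h$, so the distinct integers $r_{ij}$ lie in an interval of length $(h-1)/b$. The class $\alpha$ represents $\rho_{i'}(\omega)$, where
\[
\omega=-\sum_{S_0}c_{ij}\,\eta^{r_{ij}}\dlog z_{ij},\qquad
d_{i'}\omega=-\sum_{S_0}c_{ij}\,\delta_{ij}\,\eta^{r_{ij}}\dlog\eta.
\]
Here $\delta_{ij}$ is the determinant of the exponents of $t^ix^j$ and $z_{ij}$ in the basis $t',\eta$. It is nonzero modulo $p$ by independence. So $d_{i'}\omega$ is nonzero, and it vanishes at $\eta=\eta_0$ to order at most $(h-1)/b$. Lemma \ref{lem:reduced} now gives (\ref{eq:height}).

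As we pass to further successors, the case $b\geq2$ occurs infinitely often. Otherwise the parameter $t$ is eventually constant, and by (\ref{eq:succ}) it generates the maximal ideal of the valuation ring. Then $w$ is discrete with residue field $k$, so the completion of $F$ at $w$ is finite over $K$. This is impossible since $F/K$ is transcendental.

By (\ref{eq:height}) we therefore reach a reduced expression of height one. If $z=t^ix$ is its lexicographically least monomial, all the others lie in $z\m$. So Lemma \ref{lem:absorb} (i) applies.
\end{proof}

\begin{proposition}\label{prop:perind}
Let $k$ be algebraically closed. Every class of order $p^n$ in $\Br(F)$ has index $p^n$.
\end{proposition}
\begin{proof}
Adjoining $\mu_p$ changes neither the order nor the index. The case $n=1$ follows from Lemmas \ref{lem:val}, \ref{lem:rr2} and \ref{lem:rr1}, since $w$ has rational rank at most two. If $\alpha$ has order $p^n$, then by induction $p\alpha$ is split by an extension of degree $p^{n-1}$. This extension is again the function field of a curve over $K$, and over it $\alpha$ has index at most $p$.
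\end{proof}

\section{Admissibility when the residue field is algebraically closed}\label{sec:closed}

We keep the assumption that $k$ is algebraically closed. Then every finite extension of $K$ has cohomological dimension one and trivial Brauer group. Over $K(s)$, Proposition \ref{prop:perind} lets us detect the index at a closed point, where the residue characteristic is zero and all ramification is tame.

\begin{theorem}\label{thm:closed}
Let $k$ be algebraically closed. A finite group $G$ is admissible over $K(s)$ if and only if each Sylow subgroup $P$ of $G$ has a cyclic normal subgroup $I$ such that $P/I$ is cyclic and the image of $P$ in $\Aut(I)$ is contained in $\Gal(K(\mu_{|I|})/K)$.
\end{theorem}
\begin{proof}
Suppose that $G$ is admissible. For primes other than $p$, the condition follows from Proposition \ref{prop:nec}. Let $L$ be a maximal subfield with group $G$ of a central division algebra over $K(s)$. Let $\alpha$ be the $p$-primary part of the class of this algebra, and let $p^n$ be the largest power of $p$ dividing $|G|$. Then $\alpha$ has index $p^n$, so it has order $p^n$ by Proposition \ref{prop:perind}.

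Since $\Br(K)=0$, Faddeev's exact sequence shows that the residue map
\[
\Br(K(s))\to\bigoplus_xH^1(K(x),\Q/\Z)
\]
is injective, where $x$ runs through the closed points of the line. So $\alpha$ still has order $p^n$ over the completion $K(s)_x$ at some $x$. A completion $L_x$ of $L$ above $x$ splits $\alpha$, so the decomposition group contains a Sylow $p$-subgroup $P$ of $G$.

The field $E=L_x^P$ has degree prime to $p$ over $K(s)_x$. Hence $\alpha_E$ has index $p^n$, and $L_x$ is a maximal subfield of its division algebra. The residue field of $E$ is finite over $K$. By Lemma \ref{lem:local}, the quotient of $P$ by its cyclic inertia group $I$ is cyclic. Moreover, $P$ acts on $I$ through the cyclotomic character of that residue field. This is the required condition.

Conversely, let $P$ be a Sylow subgroup and $I$ as in the statement. Let $d$ lift a generator of $P/I$, acting on $I$ by $r\in(\Z/e)^\times$. We use the construction of Section \ref{sec:glue} with $P_1=I$, so that $|P|=ef$.

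There are a finite extension $K'/K$ and a surjection $\chi:G_{K'}\to\Z/ef$ such that $r^\chi$ is the cyclotomic character modulo $e$. If $r=1$, take $K'=K(\mu_{ef})$ and the Kummer character of a prime element. If $r\neq1$, let $K'$ be the fixed field of $r$ in $K(\mu_e)$. Since $G_{K'}$ is projective, its cyclotomic character lifts along $\Z/ef\to\langle r\rangle$. The lift is surjective because $ef$ is a prime power.

Then $\psi=(d^\chi,\chi):G_{K'}\to\tilde P$ is cyclotomic, and $o(\psi)$ lies in a trivial Brauer group. With $\phi=d^\chi$, Lemma \ref{lem:twist} (i) shows that $(\phi_s,(\chi,s))$ is a $P$-pair over $K'(s)$. It has index $ef=|P|$ at the place $s=0$, and its fibre at $s=1$ is null by Lemma \ref{lem:cyclic} (a). So $G$ is admissible by Proposition \ref{prop:glue}.
\end{proof}

The criteria of \cite{hhk11} and \cite{davidov} do not depend on the curve. In mixed characteristic no criterion for groups of all orders can have this property, as we see by comparing Theorem \ref{thm:closed} with the following statement.

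\begin{proposition}\label{prop:other}
Let $k$ be algebraically closed. Every finite $p$-group $P$ is admissible over some finite extension of $K(s)$.
\end{proposition}
\begin{proof}
We may assume $\mu_p\subset K$. The maximal pro-$p$ quotient of $G_K$ is free, and it has infinite rank because $K^\times/K^{\times p}$ is infinite. So there is a Galois extension $M/K$ with group $P$, and it is totally ramified.

Let $E$ be the henselization of $K(s)$ at the Gauss valuation. By Artin--Schreier--Witt theory over $k(s)$, it has an unramified character $\chi$ of order $|P|$. For a prime element $\pi$ of $K$, the class $(\chi,\pi)$ has index $|P|$. Over $ME$ it comes from $\Br(k(s))=0$, so $ME$ splits it. The class and its splitting descend to a finite extension of $K(s)$ inside $E$, over which $P$ is then admissible.
\end{proof}

Our results do not describe the Sylow $p$-subgroups that can occur in the remaining cases, and we end by asking for them.

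\begin{question}
Which finite $p$-groups are admissible over $\Q_p(s)$? When $k$ is algebraically closed, which are admissible over the function field of a given curve of positive genus?
\end{question}

\end{document}
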